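\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\re}{{\rm Re\,}}
\newcommand{\proof}{{\it Proof. }}
\newcommand{\eop}{\hfill $\Box$\vspace{2ex}}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}

\begin{document}
\title{The open set condition is undecidable,\\ and weak separation need not be strong}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
No algorithm decides whether an iterated function system of similitudes fulfils the open set condition. We prove this in $\RR^8,$ for maps with rational coefficients and a common contraction factor. The same holds for the weak separation condition and for the finite type property. For M\"obius maps on the line, we show that weak separation does not imply finite type. Ten maps generate a weakly separated Cantor set which is not the attractor of any analytic graph-directed system with the open set condition. Whether a weakly separated M\"obius system has such a representation is also undecidable.
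\end{abstract}

\section{Overview}\label{intro}
A finite set $F$ of contracting similitudes of $\RR^d,$ an iterated function system or IFS, has a unique nonempty compact attractor $A=\bigcup_{f\in F}f(A).$ Much of our knowledge of these self-similar sets rests on a separation hypothesis. The classical one is Moran's open set condition (OSC) \cite{Mo}. It asks for a nonempty open set $U$ whose images $f(U), f\in F,$ are disjoint and contained in $U.$

Let $F^*$ be the semigroup generated by $F,$ including the identity $id.$ The maps $f^{-1}g$ with $f,g\in F^*$ are called {\it neighbor maps.} By theorems of Bandt and Graf \cite{BG} and Schief \cite{Sch}, the OSC holds if and only if the neighbor maps of different words stay away from $id.$ It is also equivalent to positivity of the Hausdorff measure of $A$ in the similarity dimension. The weak separation condition (WSC), in the form given by Zerner \cite{Zer}, only requires that $id$ is an isolated point of the set of neighbor maps. So different words may define the same map. For a common contraction factor, the finite type condition of Ngai and Wang \cite{NW} lies between the OSC and the WSC \cite{Ng}.

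In practice, separation is verified by generating the neighbor maps of intersecting pieces until no new ones appear. When this process stops, the result is a finite automaton, and computer searches for new fractals are based on it \cite{BM}. Bandt and Barnsley \cite{BB} need only a part of this automaton. Call $f^{-1}g$ an {\it overlap map} if $ff'=gg'$ for some $f',g'\in F^*.$ We say that $F$ has {\it finite overlap type} if, for each $C,$ only finitely many overlap maps arise from pieces $f(A),g(A)$ whose diameters differ by a factor of at most $C.$ For a weakly separated IFS with equal factors and finite overlap type, they construct a graph-directed system (GIFS) \cite{MW} with the OSC which has $A$ as an attractor.

Two questions remain. Can separation always be tested? And does the WSC alone guarantee a finite description? Our main result answers the first one. Two-counter machines are recalled in Section \ref{const}. It is undecidable whether such a machine accepts \cite{Mi}.

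\begin{Theorem}\label{main}
From each two-counter machine $M$ one can compute an integer $N$ and an IFS $F_M$ of similitudes of $\RR^8,$ with rational coefficients and common factor $1/N,$ such that
\begin{enumerate}
\item[(a)] if $M$ does not accept, then $F_M$ fulfils the OSC,
\item[(b)] if $M$ accepts, then $F_M$ does not fulfil the WSC.
\end{enumerate}
Hence the OSC, the WSC, and every property between them are undecidable.
\end{Theorem}

The rational systems with the OSC are not even recursively enumerable, since the non-accepting machines are not. So no kind of finite, mechanically verifiable certificate can cover all of them. Taking for $M$ a machine which searches for a contradiction, we get an IFS which fulfils the OSC if and only if Zermelo--Fraenkel set theory is consistent. It is undecidable whether a self-similar set has positive Hausdorff measure in its similarity dimension. We shall also see that its Assouad dimension cannot be computed.

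Undecidability results for IFS were obtained by Dube \cite{Du} and by Jolivet and Kari \cite{JK}. They concern affine maps, whose different contraction rates can encode Post's correspondence problem. Similitudes have only one rate. Their rotation parts can store words, but separation depends on the {\it closure} of the set of neighbor maps, where such information tends to be lost. For instance, the closure of a finitely generated group of rational rotations is computable \cite{DJK}. In our construction the computation takes place in the closure itself.\vspace{1ex}

The second question goes back to Lau and Ngai \cite{LN}, and a positive answer is expected in \cite{BB}. It was proved for attractors which are intervals by Feng \cite{Fe} and by Hare, Hare and Rutar \cite{HHR}, and for cubes, with restrictions on the rotations, by Hare and Prandi \cite{HP}. Hare \cite{Ha} showed that the convex version of the finite type condition can fail, but his examples are of finite type for another open set. Both conditions have been extended to conformal maps \cite{LNW,AKT}, and it is pointed out in \cite{BB} that the construction given there is not tied to similitudes.

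We show that in the conformal setting the answer is negative. A {\it M\"obius IFS} is a finite set of real maps $f(z)=\frac{az+b}{cz+d}$ which send a compact interval $I$ into its interior, with $0<|f'|<1$ on $I.$ The definitions above apply without change in the group of M\"obius maps. An {\it analytic GIFS} is a finite graph-directed system of real analytic contractions of intervals. Its graph need not be strongly connected, and its maps need not be related to $F.$

\begin{Theorem}\label{moeb}
\begin{enumerate}
\item[(a)] There is a M\"obius IFS of ten maps with integer coefficients which fulfils the WSC and has infinite overlap type. Its attractor is not an attractor of any analytic GIFS with the OSC.
\item[(b)] From each two-counter machine $M$ one can compute a M\"obius IFS with integer coefficients which fulfils the WSC. If $M$ does not accept, it fulfils the OSC. If $M$ accepts, it has infinite overlap type, and its attractor is not an attractor of any analytic GIFS with the OSC.
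\end{enumerate}
\end{Theorem}

Part (b) may be compared with the recent result that mortality of $2\times2$ integer matrices is undecidable \cite{QSDL}, which we do not use. The statements on GIFS follow from a converse of the theorem of Bandt and Barnsley. It applies in particular to similitudes on the line.

\begin{Theorem}\label{conv}
Let $F$ be a M\"obius IFS with the WSC whose attractor $A$ is a Cantor set. If $A$ is an attractor of an analytic GIFS with the OSC, then $F$ has finite overlap type.
\end{Theorem}

We do not settle the second question for similitudes, nor the first one for similitudes in dimensions below eight.

Section \ref{basic} explains the mechanism behind Theorem \ref{main}. Section \ref{line} provides an IFS on the line which forces two words to run through a given graph. The IFS $F_M$ is constructed in Section \ref{const}, and Theorem \ref{main} is proved in Section \ref{prof}. The example with ten maps is given in Section \ref{small}, followed by the proof of Theorem \ref{conv} in Section \ref{gifs} and of Theorem \ref{moeb}(b) in Section \ref{large}.

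\section{The basic idea}\label{basic}
Take two pieces of equal size in the complex plane, with neighbor map $h(x)=\overline{\zeta}x+t$ where $|\zeta|=1.$ When we pass to subpieces, $h$ is replaced by $f^{-1}hg.$ Two choices of $f$ and $g$ will be used. Here $\lambda$ is small, and
\[ \omega=\textstyle\frac15(3+4i)\ .\]
This number has modulus 1. It is not an algebraic integer, hence not a root of unity.

For $f(x)=\lambda x$ and $g(x)=\lambda\overline{\omega}x,$ the pair $(\zeta,t)$ becomes $(\omega\zeta,t/\lambda).$ If $t=0,$ repetition of this step turns $\zeta$ as close as we wish to any point of the circle. So in the closure we can {\it guess an angle.}

For $f(x)=g(x)=1+\lambda x,$ the pair $(\zeta,t)$ becomes $(\zeta,(t+\overline{\zeta}-1)/\lambda).$ This is a {\it test} whether $\zeta=1.$ A failed test leaves a translation, which grows by the factor $1/\lambda$ in each step until the pieces are far apart. The danger is that a later error might cancel an earlier one. However,
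\[ \re(\overline{\zeta}-1)=-\textstyle\frac12|\zeta-1|^2\ .\]
All errors push $t$ into the same half-plane, and no cancellation is possible.

Guessing and testing on a sphere, we can enforce the relation $\cos\beta=\frac35\cos\alpha$ between two angles. This is a simple spherical linkage, in the spirit of Kempe \cite{Ke}. So an angle with cosine $(\frac35)^m$ can serve as a counter with value $m.$ We need two planes for two counters, three dimensions for the sphere, and one line for the program.

\section{An automaton on the line}\label{line}
The following construction is used for both Theorem \ref{main} and Theorem \ref{moeb}. For Theorem \ref{main}, all labels $k_e$ below are translations and $g=id.$ We write
\[ T(x):z\mapsto z+x\, ,\qquad P(y):z\mapsto\frac{z}{1+yz}\, ,\qquad D:z\mapsto\lambda z\, .\]
Both $T$ and $P$ are one-parameter groups, and
\begin{equation} D^{-1}T(x)D=T(x/\lambda)\, ,\qquad D^{-1}P(y)D=P(\lambda y)\, .\label{zoom}\end{equation}

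Let $\Gamma$ be a finite directed graph. Each edge $e$ is labelled by a M\"obius map $k_e$ whose matrix entries are polynomials in $\lambda$ with rational coefficients. For $\lambda=0$ we require that the matrix is invertible and that $k_e(0)$ is finite. This rational number $c_e$ is the {\it center} of $e.$ We always add to $\Gamma$ an isolated vertex with a loop $*$ labelled $id.$

Fix an integer $b>\max|c_e|.$ Give the vertices $q$ different positions $a_q$ of the form $10b\cdot2^j$ with $j\ge1,$ and let $I=[0,2\max a_q].$ For an edge $e$ from $q$ to $q'$ define
\begin{equation} \varphi_e(z)=a_q+k_e\bigl(\lambda(z-a_{q'})\bigr)\, .\label{phi}\end{equation}
The {\it IFS of $\Gamma$} consists of the $\varphi_e$ with $e\not=*.$ The map $\varphi_*$ will only be used to define open sets. For an arbitrary word $u=e_1\dots e_n$ of edges, not necessarily a path, let $\varphi_u=\varphi_{e_1}\cdots\varphi_{e_n}.$

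For vertices $q,r$ and a M\"obius map $g,$ put $[q,r,g]=T(a_q)\,g\,T(-a_r).$ If $e$ leads from $q$ to $q',$ and $e'$ from $r$ to $r',$ then
\begin{equation} \varphi_e^{-1}\,[q,r,g]\,\varphi_{e'}=[q',r',D^{-1}k_e^{-1}gk_{e'}D]\, .\label{step}\end{equation}
We call $[q,r,g]$ {\it regular} if $q\not=r$ and $g$ is a product of at most three maps $T(x),P(y)$ whose arguments have modulus at most $2\lambda,$ except possibly for one factor $T(x)$ with $1\le x\le1+\lambda.$ The {\it offset} is 1 if this exceptional factor is present, and 0 otherwise.

\begin{Proposition}\label{match}
One can compute $N_0$ such that for $\lambda=1/N$ with $N\ge N_0$ all $\varphi_e$ map $I$ into its interior, $\sum_e\max_I|\varphi_e'|<\frac14,$ and the following holds.
\begin{enumerate}
\item[(i)] If $\varphi_e(I)$ meets $\varphi_{e'}(I),$ then $e,e'$ start at the same vertex and $c_e=c_{e'}.$
\item[(ii)] Let $h=[q,r,g]$ be regular with offset $d.$ If $\varphi_e(I)$ meets $h\varphi_{e'}(I),$ then $e$ starts at $q,$ $e'$ starts at $r,$ and $c_e-c_{e'}=d.$
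\item[(iii)] A regular map and its inverse have derivative between $\frac12$ and $2$ on $I,$ and they move each point of $I$ by more than 1.
\end{enumerate}
\end{Proposition}

\proof The interval $I$ does not depend on $\lambda.$ If $e$ starts at $p,$ then $\varphi_e$ differs on $I$ from the constant $a_p+c_e$ by $O(\lambda),$ in the $C^1$ norm. In the same sense, a regular map and its inverse differ by $O(\lambda)$ from the translations by $\pm(a_q-a_r+d).$ The constants are uniform and can be computed from the coefficients. This proves (iii) and the first two assertions.

In (ii), let $e$ start at $p$ and $e'$ at $p'.$ The two intervals are within $O(\lambda)$ of the numbers $a_p+c_e$ and $a_q-a_r+d+a_{p'}+c_{e'}.$ These belong to a known finite set of rationals. So for small $\lambda$ they must be equal when the intervals meet. All positions are multiples of $10b,$ and $|c_e-c_{e'}-d|<10b.$ Hence $c_e-c_{e'}=d$ and $a_p+a_r=a_q+a_{p'}.$ A sum of two powers of 2 determines its terms. Since $q\not=r,$ we get $p=q$ and $p'=r.$ In (i) we obtain $a_p+c_e=a_{p'}+c_{e'}$ and conclude in the same way. \eop

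Two words $u,v$ of equal length form a {\it touching pair} if their first letters differ and $\varphi_u(I)$ meets $\varphi_v(I).$ The map $\varphi_u^{-1}\varphi_v$ is the {\it state} of the pair. Nonempty prefixes of equal length again form a touching pair. Thus we can read a touching pair letter by letter. Proposition \ref{match} tells which pairs of edges may come next, and \eqref{step} gives the new state. Exchanging $u$ and $v$ inverts the state.

\section{Construction of the IFS}\label{const}
A {\it two-counter machine} $M$ has finitely many states, among them an initial state $s_0$ and a final state $s_f,$ and two counters with values in $\{0,1,2,...\}.$ Each of its finitely many instructions leads from a state $s\not=s_f$ to a state $s'$ and concerns one counter. It is an increment, a decrement, or a zero test. A decrement can only be executed if the counter is positive, and a zero test only if it is zero. Several instructions may leave one state. The machine {\it accepts} if some run leads from $s_0,$ with both counters zero, to $s_f.$\vspace{1ex}

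{\bf The registers. } Write $\RR^8=\RR\times H$ with $H=\RR^3\oplus\CC\oplus\CC.$ The group $G=SO(3)\times S^1\times S^1$ acts on $H.$ Let $n_0=(0,0,1)$ in the first summand, let $n_1,n_2$ be the vectors 1 in the two planes, and $n=n_0+n_1+n_2.$ For $O\in G$ we call the components of
\[ On=(y,\zeta_1,\zeta_2)\in S^2\times S^1\times S^1 \]
the {\it registers.} The value $m$ of counter $j$ is represented by $\re\zeta_j=(\frac35)^m.$ So the value 0 means $On_j=n_j.$ The third coordinate of a vector in $\RR^3$ will be called its {\it height.}

For $\zeta\in S^1,$ let $X(\zeta)$ and $Z(\zeta)$ be the rotations of $\RR^3$ by the angle $\arg\zeta$ around the first and the third axis. Let $Y$ be the rotation around the second axis with $Yn_0=(\frac45,0,\frac35).$ These maps act trivially on the two planes. For $j=1,2,$ the coupled rotation $C_j(\zeta)\in G$ acts as $X(\zeta)$ on $\RR^3,$ multiplies plane $j$ by $\overline{\zeta},$ and fixes the other plane. We note that
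\begin{equation} C_j(\zeta)\ \mbox{ does not change the vector }\ X(\zeta_j)y\, .\label{inv}\end{equation}

{\bf The program graph. } We build a graph $\Pi$ whose edges carry a rotation $R_e\in G$ and a vector $p_e\in H.$ An edge marked `test $j$', where $j\in\{0,1,2\},$ has $R_e=id$ and $p_e=n_j.$ Every other edge has $p_e=0$ and is marked by its rotation. We start with the states of $M$ and a root $o.$

An edge $id$ leads from $o$ to $s_0,$ and another one from $s_f$ to $o.$ At $s_f$ there are four loops $X(\omega),Z(\omega),C_1(\omega),C_2(\omega).$ A zero test of counter $j$ becomes an edge `test $j$' from $s$ to $s'.$ An increment or decrement of counter $j$ becomes a chain with four new vertices,
\begin{equation}
s\xrightarrow{\ S\ }\boxed{C_j(\omega)}\xrightarrow{{\rm test}\ j}\boxed{Z(\omega)}\xrightarrow{\ id\ }\boxed{C_j(\omega)}\xrightarrow{S'^{-1}}\circ\xrightarrow{{\rm test}\ 0}s'\, .
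\label{chain}\end{equation}
A box is a vertex with a loop which carries the indicated rotation. We take $(S,S')=(Y,id)$ for an increment, and $(S,S')=(id,Y)$ for a decrement. Let $\kappa,\kappa'\in\{\frac35,1\}$ be the heights of $Sn_0$ and $S'n_0.$ Then
\begin{equation} X(\zeta)Sn_0\ \mbox{ has height }\ \kappa\,\re\zeta\, ,\qquad X(\zeta)S'n_0\ \mbox{ has height }\ \kappa'\,\re\zeta\, .\label{height}\end{equation}
If the instruction changes the counter from $m$ to $m',$ then $\kappa(\frac35)^m=\kappa'(\frac35)^{m'}.$\vspace{1ex}

{\bf The maps. } Let $\Gamma$ consist of a left and a right copy of $\Pi,$ glued at the root. The copies of vertices, edges and paths are marked by $L$ and $R.$ Choose different integers $c_e$ for the edges of $\Pi,$ and label both $e^L$ and $e^R$ by $T(c_e).$ Take $\lambda=1/N$ with $N\ge\max\{N_0,1000\}.$ The IFS $F_M$ consists of the maps
\begin{equation}
f_{e^L}(z,x)=\bigl(\varphi_{e^L}(z),\ p_e+\lambda x\bigr)\, ,\qquad f_{e^R}(z,x)=\bigl(\varphi_{e^R}(z),\ p_e+\lambda R_e^{-1}x\bigr)
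\label{maps}\end{equation}
on $\RR\times H,$ for all edges $e$ of $\Pi.$ They are rational similitudes with factor $\lambda.$ These maps, and the auxiliary map $f_*(z,x)=(\varphi_*(z),\lambda x),$ send the set $Q=I\times\{|x|\le2\}$ into itself.

\begin{Proposition}\label{track}
Up to exchanging the two words, a touching pair of $\Gamma$ either has the form $w^L,w^R$ for a path $w$ in $\Pi$ which starts at $o,$ or it begins with $w^L,w^R$ for a path $w$ from $o$ to $o.$ For every path $w$ from $o$ to $o$ we have $\varphi_{w^L}=\varphi_{w^R}.$
\end{Proposition}

\proof By Proposition \ref{match}(i), the first letters are the two copies of the edge from $o$ to $s_0.$ They lead to the state $[s_0^L,s_0^R,id].$ In a state $[q^L,q^R,id]$ with $q\not=o,$ Proposition \ref{match}(ii) admits only pairs $e^L,e^R$ where $e$ starts at $q.$ If $e$ ends at $q',$ the next state is $[q'^L,q'^R,id]$ by \eqref{step}. For $q'=o$ this is the identity. \eop

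For a path $w=e_1\dots e_L$ starting at $o,$ let $h_w$ be the $H$-component of $f_{w^L}^{-1}f_{w^R}.$ With $O_0=id$ and $O_i=R_{e_i}\cdots R_{e_1},$ we get from \eqref{maps}
\begin{equation}
h_w(x)=O_L^{-1}x+t_w\, ,\qquad t_w=\sum_{i=1}^L\lambda^{i-1-L}\bigl(O_{i-1}^{-1}p_{e_i}-p_{e_i}\bigr)\, .
\label{hw}\end{equation}
The {\it error} of the $i$-th edge is $\delta_i=|O_{i-1}p_{e_i}-p_{e_i}|.$ It is zero unless $e_i$ is a test. Since $G$ preserves the three summands of $H,$ we have
\[ n\cdot(n_j-O^{-1}n_j)=1-(On_j)\cdot n_j=\textstyle\frac12|On_j-n_j|^2\quad\mbox{ for }O\in G\, .\]
This gives the formula on which the proof is based:
\begin{equation} -n\cdot t_w=\frac12\sum_{i=1}^L\lambda^{i-1-L}\,\delta_i^2\ .\label{squares}\end{equation}

\section{Proof of undecidability}\label{prof}
First we show that two pieces can only stay together along a correct computation.

\begin{Proposition}\label{sound}
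Let $w$ be a path in $\Pi$ from $o$ to its first return to $o.$ If $f_{w^L}(Q)$ meets $f_{w^R}(Q),$ then $M$ accepts.
\end{Proposition}

\proof The assumption implies $|t_w|\le4.$ Since $|n|<2$ and all terms in \eqref{squares} are nonnegative,
\[ \delta_i\le4\rho^{L+1-i}\quad\mbox{ with }\rho=\sqrt{\lambda}\, .\]
The path runs through a sequence of $\ell$ instructions from $s_0$ to $s_f,$ then through some loops at $s_f,$ and then to $o.$ We must show that all these instructions can be executed. An edge which belongs to one of the first $k$ instructions is followed by at least $\ell-k+1$ edges. So its error is at most
\[ \varepsilon_k=4\rho^{\ell-k+2}\, .\]

Fix a counter $j.$ Suppose that instruction $k$ is an increment or decrement of this counter, and that the register $\zeta_j$ changes from $\zeta$ to $\zeta'$ while the path runs through \eqref{chain}. We follow the height of $X(\zeta_j)y.$

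At the beginning of the chain $|y-n_0|\le\varepsilon_k,$ because $y$ has not moved since the last test 0, or since the start. So after the edge $S$ the height is within $\varepsilon_k$ of $\kappa\,\re\zeta,$ by \eqref{height}. The first loop does not change it, by \eqref{inv}. At test $j$ we have $|\zeta_j-1|\le\varepsilon_k.$ Thus $X(\zeta_j)y$ is within $\varepsilon_k$ of $y$ during the second loop. That loop preserves the height of $y,$ and so it changes the height of $X(\zeta_j)y$ by at most $2\varepsilon_k.$ The third loop does not change it. After this loop $|y-S'n_0|\le\varepsilon_k,$ because of the final test 0. So the height is within $\varepsilon_k$ of $\kappa'\,\re\zeta'.$ Altogether,
\begin{equation} |\kappa'\,\re\zeta'-\kappa\,\re\zeta|\le4\varepsilon_k\, .\label{link}\end{equation}
No other instruction moves $\zeta_j.$

Let $m_k\in\ZZ$ be the number of increments minus the number of decrements of counter $j$ among the first $k$ instructions. Let $E_k=|\re\zeta_j-(\frac35)^{m_k}|$ after these instructions. Then $E_0=0,$ and \eqref{link} gives $E_k\le2E_{k-1}+8\varepsilon_k.$ Hence
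\[ E_k\le32\sum_{i=1}^k2^{k-i}\rho^{\ell-i+2}\le32\lambda\sum_{i=0}^\infty(2\rho)^i\le64\lambda<0.07\, .\]
So $(\frac35)^{m_k}<1.07,$ which means $m_k\ge0$ for all $k.$ If instruction $k$ is a zero test of counter $j,$ then $\re\zeta_j\ge1-\varepsilon_k\ge1-4\lambda.$ In this case $(\frac35)^{m_k}>0.9,$ and $m_k=0.$ This holds for both counters. Thus the instructions form an accepting run. \eop

{\it Proof of Theorem \ref{main}(a). } Assume that $M$ does not accept. Define
\begin{equation} U=\bigcup_{f\in F_M^*}ff_*({\rm int\,}Q)\, .\label{open}\end{equation}
This set is open, bounded and nonempty, and each map of $F_M$ sends it into itself. Suppose that the images of $U$ under two different maps meet. Then there are words $u,v$ with different first letters such that $f_{u*}(Q)$ meets $f_{v*}(Q).$ Let $|u|\le|v|,$ and cut $v*$ to the length of $u*.$ Projection to the first coordinate shows that we have a touching pair. Since it contains the letter $*,$ it is not of the form $w^L,w^R.$ By Proposition \ref{track} it begins with the two copies of a path $w$ from $o$ to $o,$ which we stop at its first return. Then $f_{w^L}(Q)$ meets $f_{w^R}(Q),$ and Proposition \ref{sound} gives a contradiction. \eop

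{\it Proof of Theorem \ref{main}(b). } We say that $O\in G$ is {\it attained} at a vertex $q$ of $\Pi$ if the linear map $O^{-1}$ is a limit of maps $h_w$ for paths $w$ from $o$ to $q.$ The attained elements form a closed set. For a fixed edge $e$ from $q$ to $q',$ the map $h_{we}$ depends continuously on $h_w.$ So \eqref{maps} yields the following rule:
\begin{center} if $O$ is attained at $q$ and $Op_e=p_e,$ then $R_eO$ is attained at $q'.$\end{center}
The positive powers of $\omega$ are dense in $S^1.$ Thus a loop $C_j(\omega),$ $X(\omega)$ or $Z(\omega)$ allows us to apply $C_j(\zeta),$ $X(\zeta)$ or $Z(\zeta)$ for every $\zeta\in S^1.$

Take an accepting run. We claim that for each of its configurations, with state $s$ and counters $m_1,m_2,$ some $O$ with registers $y=n_0$ and $\re\zeta_j=(\frac35)^{m_j}$ is attained at $s.$ At the start, $O=id$ will do. A zero test is passed since $On_j=n_j.$

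For an increment or decrement from $m$ to $m'\ge0,$ let $\zeta$ be the present value of $\zeta_j,$ and choose $\zeta'\in S^1$ with $\re\zeta'=(\frac35)^{m'}.$ After the edge $S,$ we apply $C_j(\zeta)$ in the first loop of \eqref{chain}. Now $\zeta_j=1$ and $y=X(\zeta)Sn_0,$ and test $j$ is passed. By \eqref{height}, the unit vectors $y$ and $X(\zeta')S'n_0$ have the same height. So the second loop can turn $y$ into $X(\zeta')S'n_0.$ In the third loop we apply $C_j(\overline{\zeta'}),$ which gives $\zeta_j=\zeta'$ and $y=S'n_0.$ The next edge restores $y=n_0,$ and test 0 is passed. This proves the claim.

So some element is attained at $s_f.$ The four circle groups of the loops at $s_f$ generate $G.$ Hence every element of $G$ is attained at $s_f,$ and then at $o.$ By Proposition \ref{track}, the neighbor maps of paths from $o$ to $o$ fix the first coordinate. Thus the closure of the set of neighbor maps contains the whole group $\{id\}\times G,$ and $id$ is not an isolated neighbor map. \eop

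{\it Remark. } Adding unreachable instructions, we can assume that all three tests occur in $\Pi.$ Then $A$ is not contained in a hyperplane. Indeed, the direction space of its affine hull is invariant under $G.$ So it is a sum of some of the four inequivalent irreducible summands of $\RR^8.$ The fixed points of the maps \eqref{maps} show that $A$ has a nontrivial projection to each summand. Consequently, the usual versions of the WSC agree for $F_M$ \cite{Zer}.

A self-similar set which does not lie in a hyperplane has Assouad dimension at least 1 if the WSC fails, and equal to its Hausdorff dimension if the WSC holds \cite{FHOR}. Choose $N\ge({\rm card\,}F_M)^2,$ so that the similarity dimension is at most $\frac12.$ Then the Assouad dimension of $A$ is at least 1 if $M$ accepts, and at most $\frac12$ otherwise. No algorithm computes it with an error below $\frac14.$

\section{A small example with infinite overlap type}\label{small}
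From now on we work with M\"obius maps on the line. The IFS of a graph $\Gamma$ has an attractor of Lebesgue measure zero, by Proposition \ref{match}. In our examples it is not a point, so it is a Cantor set.

\begin{Proposition}\label{wsc}
Assume that the state of each touching pair is $id,$ a regular map, or the inverse of a regular map. Then the IFS of $\Gamma$ fulfils the WSC. If infinitely many of these states are overlap maps, the IFS has infinite overlap type.
\end{Proposition}

\proof Suppose that $\varphi_u^{-1}\varphi_v$ and its inverse move each point of $I$ by less than 1. Then $\varphi_u(I)$ meets $\varphi_v(I).$ By symmetry we can write $v=v_1v_2$ with $|v_1|=|u|.$ Cancelling a common prefix, we see that $h=\varphi_u^{-1}\varphi_{v_1}$ is $id$ or the state of a touching pair. If $v_2$ were nonempty, then $h\varphi_{v_2}(I)$ would be less than half as long as $I,$ which is impossible. So $\varphi_u^{-1}\varphi_v=h,$ and $h=id$ by Proposition \ref{match}(iii).

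For a touching pair $u,v$ with state $h,$ there is a point $x\in I$ with $h(x)\in I.$ We have $\varphi_v'(x)=\varphi_u'(h(x))h'(x)$ and $\frac12\le h'(x)\le2.$ By bounded distortion, recalled in \eqref{dist} below, the two pieces have comparable diameters. This proves the second assertion. \eop

Now let $W(z)=1/(1+z).$ This map has center 1, and $W^{-1}P(y)W=T(y).$ Our graph consists of two cycles through a root $o,$
\[ o\xrightarrow{\ id\ }1\xrightarrow{\ W\ }2\xrightarrow{T(2)}o\qquad\mbox{ and }\qquad o\xrightarrow{P(1)}1'\xrightarrow{\ W\ }2'\xrightarrow{T(1)}o\, ,\]
and a loop labelled $id$ at each of the vertices $1,2,1',2'.$ This gives ten maps, and seven of them are affine.

We determine the states of touching pairs from \eqref{zoom} and \eqref{step}. The only different edges with the same initial vertex and the same center are those which leave $o.$ Up to inversion, they lead to $[1,1',P(\lambda)].$ At the vertices 1 and $1'$ the centers are 0 and 1. So $[1,1',P(\lambda^n)]$ with $n\ge1,$ which has offset 0, admits the two successors
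\[ [1,1',P(\lambda^{n+1})]\qquad\mbox{ and }\qquad[2,2',T(\lambda^{n-1})]\, .\]
At vertex 2 the centers are 0 and 2, and at $2'$ they are 0 and 1. For $n\ge1,$ the state $[2,2',T(\lambda^n)]$ has offset 0. It admits only the two loops, which lead to $[2,2',T(\lambda^{n-1})].$ The state $[2,2',T(1)]$ has offset 1. It admits only the two edges to $o,$ which lead to $id.$ From there the process starts anew.

Thus the WSC holds by Proposition \ref{wsc}. Let $f_1,...,f_5$ be the maps of the first cycle, with loops $f_2$ and $f_4,$ and let $g_1,...,g_5$ be those of the second cycle. The calculation shows
\begin{equation} f_1f_2^nf_3f_4^nf_5=g_1g_2^ng_3g_4^ng_5\quad\mbox{ for all }n\ge0\, .\label{rel}\end{equation}
So the different maps $(f_1f_2^n)^{-1}g_1g_2^n=[1,1',P(\lambda^{n+1})]$ are overlap maps, and the overlap type is infinite. Together with Theorem \ref{conv}, this proves Theorem \ref{moeb}(a).\vspace{1ex}

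{\it Remark. } The number $n$ is stored in the nonlinear part of the neighbor map, which shrinks under magnification. This device is not available for similitudes. If $f,g$ are similitudes with equal factors and the sequence $f^{-n}hg^n$ is bounded, then it returns arbitrarily close to $h.$ Under the WSC, overlap maps are isolated among the neighbor maps. So for an overlap map $h$ such a sequence is periodic.

\section{A GIFS with the OSC forces finite overlap type}\label{gifs}
We now prove Theorem \ref{conv}. An analytic GIFS has a compact interval $I_k$ for each vertex $k$ of a finite directed graph without sinks. Each edge $e$ from $k$ to $l$ carries a real analytic map $\chi_e:I_l\to I_k$ with $0<|\chi_e'|<1.$ The attractors are the nonempty compact sets with $B_k=\bigcup\chi_e(B_l),$ where the union runs over the edges starting at $k.$ The OSC asks for nonempty open sets $U_k\subset I_k$ such that the corresponding $\chi_e(U_l)$ are disjoint subsets of $U_k.$ We assume the OSC and $A=B_1.$

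For a path $\gamma$ from 1 to $l,$ let $\chi_\gamma$ be the composed map, $A_\gamma=\chi_\gamma(B_l)$ its {\it cylinder,} and $r_\gamma$ the length of $\chi_\gamma(I_l).$ For $f\in F^*,$ let $r_f$ be the length of $f(I).$ All maps extend holomorphically to the complex $\delta$-neighborhoods $\Omega$ of $I$ and $\Omega_l$ of $I_l,$ for a small $\delta.$ The standard bounded distortion estimate gives a constant $K$ with
\begin{equation} r_f/K\le|f'|\le Kr_f\ \mbox{ on }\Omega\, ,\qquad r_\gamma/K\le|\chi_\gamma'|\le Kr_\gamma\ \mbox{ on }\Omega_l\, .\label{dist}\end{equation}
In particular, $f(\Omega)$ contains the neighborhood of $f(I)$ with radius $\delta r_f/K.$

We need two counting facts. Consider the $g\in F^*$ for which $r_g$ is comparable to $r_f$ and $g(I)$ is within a fixed multiple of $r_f$ from $f(I).$ By \eqref{dist} and Montel's theorem, $f$ and $g$ belong to a fixed compact set of M\"obius maps after a common affine rescaling. So the $f^{-1}g$ lie in a fixed compact set. By the WSC, the quotient $g^{-1}\tilde{g}$ of two of them is not close to $id.$ {\it Thus the number of these $g$ is bounded, independently of $f.$} A bound of this kind is taken as the definition of the WSC in \cite{LNW,AKT}.

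For small $r,$ let $\Sigma(r)$ be the set of paths from vertex 1 which are stopped as soon as $r_\gamma\le r.$ Their cylinders cover $A.$ The sets $\chi_\gamma(U_l)$ with $\gamma\in\Sigma(r)$ are disjoint, and each contains an interval of length comparable to $r.$ {\it Thus, for fixed $C,$ an interval of length $Cr$ meets $A_\gamma$ for a bounded number of $\gamma\in\Sigma(r).$}

The next proposition adapts Schief's idea of a piece with a maximal number of neighbors \cite{Sch}, which is also used in \cite{BB}.

\begin{Proposition}\label{sat}
There is an open set $V\subset I$ such that $V\cap A$ is dense in $A,$ and $f(V)\cap A=f(V\cap A)$ for all $f\in F^*.$
\end{Proposition}

\proof Take an open interval $J\supset A$ with closure in the interior of $I.$ For $w\in F^*,$ let $S(w)$ be the set of $g\in F^*$ such that $w^{-1}g(I)$ is a subinterval of $I$ with length at least $c.$ We choose $c>0$ so small that for all $w$
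\begin{equation} A\cap w(J)\subset\bigcup_{g\in S(w)}g(A)\, .\label{cover}\end{equation}
To see that this is possible, follow an address of a point of $A\cap w(J)$ up to the first $g$ with $g(I)\subset w(I).$ Unless $w=id,$ the preceding interval joins $w(J)$ to the complement of $w(I).$ By \eqref{dist}, its length, and hence $r_g,$ is at least a fixed multiple of $r_w.$

The cardinality of $S(w)$ is bounded. Fix a $w$ for which it is maximal. Since $fS(w)\subseteq S(fw),$ equality holds for all $f\in F^*.$ If $x\in w(J)$ and $f(x)\in A,$ then \eqref{cover} for $fw$ gives $f(x)\in fg(A)$ with $g\in S(w),$ and so $x\in A.$ It follows that $V=\bigcup_{f\in F^*}fw(J)$ has the required properties. \eop

Thus every piece $f(A)$ contains a nonempty relatively open subset of $A.$ Moreover, $V$ contains an interval which misses $A,$ and all its images under $F^*$ miss $A.$ By \eqref{dist}, there is a $\sigma>0$ such that for $x\in A$ and $0<r\le1,$
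\begin{equation} [x-r,x+r]\ \mbox{ contains an interval of length }\sigma r\mbox{ which misses }A\, .\label{por}\end{equation}
This implies a rigidity property, of a kind known for separated Cantor sets \cite{CP}.

\begin{Proposition}\label{rigid}
Let $\Delta$ be a complex disk with center in $A.$ If holomorphic maps $g_n$ converge uniformly to $id$ on $\Delta,$ and $g_n(A\cap\Delta)\subset A,$ then $g_n=id$ for large $n.$
\end{Proposition}

\proof Fix an integer $m>4/\sigma.$ Let $x\in A$ lie in the concentric disk of half the radius, and suppose that $t=|g_n(x)-x|>0.$ For large $n,$ independently of $x,$ the iterates $x_i=g_n^i(x)$ with $0\le i\le2m$ stay in a fixed compact subdisk of $\Delta$ where $g_n'$ is very close to 1. They belong to $A,$ and they form a monotone sequence with steps between $t/2$ and $2t.$ So in the interval of radius $mt/2$ around $x_m,$ no gap of $A$ is longer than $2t.$ This contradicts \eqref{por}. Hence $g_n$ fixes all these points $x.$ Since $A$ has no isolated points, $g_n=id.$ \eop

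\begin{Proposition}\label{stab}
Let $\gamma$ be a path, and let $\alpha_n\in F^*$ fulfil $\alpha_n(A)\subset A_\gamma$ and $r_n/C\le r_{\alpha_n}\le Cr_n$ for some numbers $r_n.$ Let $\eta>0$ be small enough, depending on $\gamma$ and $C.$ Then along a subsequence there are extensions $\gamma_{n,1},...,\gamma_{n,p}\in\Sigma(\eta r_n)$ of $\gamma$ whose cylinders cover $\alpha_n(A),$ such that $\chi_{\gamma_{n,i}}=\alpha_n\psi_i$ with maps $\psi_1,...,\psi_p$ which do not depend on $n.$
\end{Proposition}

\proof For small $\eta$ we have $\eta r_n<r_\gamma$ for all $n.$ Take all extensions $\gamma_{n,i}\in\Sigma(\eta r_n)$ of $\gamma$ whose cylinders meet $\alpha_n(A).$ They cover $\alpha_n(A),$ and their number is bounded. Along a subsequence, this number and the terminal vertices $l_i$ are constant. By \eqref{dist}, for small $\eta$ the maps $\psi_{n,i}=\alpha_n^{-1}\chi_{\gamma_{n,i}}$ send $\Omega_{l_i}$ into $\Omega,$ with derivatives bounded away from zero. Along a further subsequence they converge locally uniformly to maps $\psi_i$ with nonvanishing derivative. These are real and strictly monotone on $\Omega_{l_i}\cap\RR.$

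The compact sets $\psi_i(B_{l_i})$ cover $A.$ We discard the indices $i$ for which $A\cap\psi_i(B_{l_i})$ is nowhere dense in $A.$ The remaining sets still cover $A.$ It suffices to show that $\psi_{n,i}=\psi_i$ for each remaining $i$ and large $n.$

Choose a point of $V$ in the relative interior of $A\cap\psi_i(B_{l_i}).$ Around this point take a small closed disk $\Delta$ such that $\Delta\cap\RR\subset V,$ the real inverse $\psi_i^{-1}$ extends holomorphically to $\Delta,$ and $\psi_i^{-1}(A\cap\Delta)\subset B_{l_i}.$ Then $g_n=\psi_{n,i}\psi_i^{-1}$ converges uniformly to $id$ on $\Delta.$ For large $n$ and all $x\in A\cap\Delta$ we have $g_n(x)\in V$ and $\alpha_ng_n(x)\in A_{\gamma_{n,i}}\subset A.$ Proposition \ref{sat} gives $g_n(x)\in A,$ and Proposition \ref{rigid} gives $g_n=id.$ \eop

{\it Proof of Theorem \ref{conv}. } Call two paths incomparable if neither extends the other. The number of pairwise incomparable paths whose cylinders share a point is bounded. Indeed, for small $r$ they extend to different paths in $\Sigma(r)$ whose cylinders contain this point.

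Suppose that there are infinitely many different overlap maps $h_n=\alpha_n^{-1}\beta_n$ where $r_{\alpha_n}$ and $r_{\beta_n}$ are comparable. We claim the following. {\it If $A_\gamma$ contains a nonempty relatively open set $E\subset A,$ then $\gamma$ has two incomparable extensions whose cylinders both contain some nonempty relatively open subset of $E.$} Starting from the empty path and applying the claim repeatedly, we get arbitrarily many pairwise incomparable paths whose cylinders share a point. This is a contradiction.

To prove the claim, take $f\in F^*$ with $f(A)\subset E,$ and replace $\alpha_n,\beta_n$ by $f\alpha_n,f\beta_n.$ This does not change $h_n,$ and the sizes remain comparable. Apply Proposition \ref{stab} first to the $\alpha_n$ and then to the $\beta_n,$ with the same $\eta$ and $r_n=r_{\alpha_n}.$ We obtain paths $\gamma_{n,i}$ with maps $\alpha_n\psi_i,$ and paths $\tilde{\gamma}_{n,j}$ with maps $\beta_n\tilde{\psi}_j.$ If $\gamma_{n,i}=\tilde{\gamma}_{n,j},$ then $\psi_i=h_n\tilde{\psi}_j,$ and this equation determines $h_n.$ So it holds for at most one $n$ for each pair $i,j.$ Hence for some $n$ the two families of paths are disjoint. As different members of $\Sigma(\eta r_n),$ all these paths are incomparable.

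Since $h_n$ is an overlap map, $\alpha_n(A)\cap\beta_n(A)$ contains a piece, and thus a nonempty relatively open subset of $E.$ This subset is covered by finitely many closed cylinders of the first family. So one of them contains a smaller nonempty relatively open set. In the same way, a cylinder of the second family contains a still smaller one. This proves the claim. \eop

\section{Counter machines on the line}\label{large}
It remains to prove Theorem \ref{moeb}(b). The example of Section \ref{small} stores one number. We now store two, so that the states of touching pairs follow the runs of $M.$

First we modify $M$ without changing whether it accepts. In the former final state, both counters may now be raised and lowered freely. From there, two zero tests lead to the new final state $s_f.$ Then $s_f$ is reached only with both counters zero. If $M$ accepts, infinitely many configurations lie on accepting runs.

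We use the maps $J_c(z)=c/(1-cz)$ with center $c,$ and $W_\pm(z)=1/(z\pm2)$ with centers $\pm\frac12.$ Direct calculation shows
\begin{equation}
J_c^{-1}P(-y)J_c=T(y)\, ,\qquad W_\pm^{-1}P(y)W_\pm=T(y)\, ,\qquad W_+^{-1}T(1)W_-=P(-1)\, .
\label{ids}\end{equation}
The graph $\Gamma$ has a root $o$ and two vertices $s^L,s^R$ for each state $s$ of $M.$ Each $s^L$ and $s^R$ carries a loop labelled $id.$ The configuration with state $s$ and counters $m,n$ is represented by the regular map
\begin{equation} [s^L,s^R,g_{m,n}]\quad\mbox{ with }\ g_{m,n}=T(1)P(-\lambda^{m+2}-\lambda^{m+n+4})\, .\label{conf}\end{equation}
Two edges with center 0 leave the root. One goes to $s_0^L$ with label $id,$ the other to $s_0^R$ with label $T(\lambda)P(-\lambda-\lambda^3).$ They produce $[s_0^L,s_0^R,g_{0,0}].$ Two edges enter the root, from $s_f^L$ with label $T(1)J_3$ and from $s_f^R$ with label $P(\lambda^2+\lambda^4)J_3.$ They transform $[s_f^L,s_f^R,g_{0,0}]$ into $id.$

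Give the instructions different numbers $c\in\{3,6,9,...\}.$ Suppose that instruction $c$ leads from $s$ to $s'$ and changes the counters from $m,n$ to $m',n'.$ The integers
\[ i=1+(m'+n')-(m+n)\qquad\mbox{ and }\qquad j=1+n'-n \]
belong to $\{0,1,2\}$ and depend only on the instruction. We add two chains with new inner vertices:
\begin{gather*}
s^L\xrightarrow{T(1)J_c}\circ\xrightarrow{P(-\lambda^i)}\boxed{id}\xrightarrow{W_+}s'^L\, ,\\
s^R\xrightarrow{J_c}\circ\xrightarrow{id}\Diamond_1\xrightarrow{T(-1)}\circ\xrightarrow{P(\lambda^j)}\Diamond_2\xrightarrow{W_-}\boxed{id}\xrightarrow{T(-1)P(-1)}s'^R\, .
\end{gather*}
As before, a box is a vertex with a loop. If the instruction is a zero test of counter $k,$ then $\Diamond_k$ is a vertex without loop. If it is a decrement of counter $k,$ then $\Diamond_k$ stands for $\circ\xrightarrow{id}\boxed{id}.$ Otherwise $\Diamond_k$ is $\boxed{id}.$ Thus the number of edges $id$ used within $\Diamond_k$ is zero, positive, or arbitrary, respectively.

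Table \ref{tab} shows how $g_{m,n}$ is transformed along the two chains. Each row follows from the preceding one by \eqref{zoom}, \eqref{step} and \eqref{ids}. In rows 3 to 6 the left path uses the loop of its chain, and in rows 8 to 10 the loop at $s'^L.$

\begin{table}[h]
\[
\begin{array}{r|c|c|c|l}
 &\mbox{left}&\mbox{right}&\mbox{steps}&\mbox{resulting map }g\\ \hline
1&T(1)J_c&J_c&1&T(\lambda^{m+1}+\lambda^{m+n+3})\\
2&P(-\lambda^i)&id&1&P(\lambda^{i+1})\,T(\lambda^m+\lambda^{m+n+2})\\
3&id&id&m&P(\lambda^{i+m+1})\,T(1+\lambda^{n+2})\\
4&id&T(-1)&1&P(\lambda^{i+m+2})\,T(\lambda^{n+1})\\
5&id&P(\lambda^j)&1&P(\lambda^{i+m+3})\,T(\lambda^n)\,P(\lambda^{j+1})\\
6&id&id&n&P(\lambda^{m'+n'+4})\,T(1)\,P(\lambda^{n'+2})\\
7&W_+&W_-&1&T(\lambda^{m'+n'+3})\,P(-\lambda)\,T(\lambda^{n'+1})\\
8&id&id&n'+1&T(\lambda^{m'+2})\,P(-\lambda^{n'+2})\,T(1)\\
9&id&T(-1)P(-1)&1&T(\lambda^{m'+1})\,P(-\lambda-\lambda^{n'+3})\\
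10&id&id&m'+1&g_{m',n'}
\end{array}
\]
\caption{The execution of one instruction, starting from $g_{m,n}.$}\label{tab}
\end{table}

\begin{Proposition}\label{sim}
From a state \eqref{conf} with $s\not=s_f,$ a touching pair can only continue by choosing an instruction which leaves $s$ and following Table \ref{tab}. All states on the way are regular. If the instruction cannot be executed for the counters $m,n,$ the pair has no continuation to row 7.
\end{Proposition}

\proof We apply Proposition \ref{match}(ii). The centers of the available edges belong to the following sets.
\[
\begin{array}{l|c|c|c|c|c|c}
\mbox{rows}&1,10&2&3,4&5&6,7&8,9\\ \hline
\mbox{left}&0,4,7,...&0&0,\frac12&0,\frac12&0,\frac12&0,4,7,...\\
\mbox{right}&0,3,6,...&0&0,-1&0&0,-\frac12&0,-1
\end{array}
\]
Except at the root, an edge is determined by its initial vertex and its center. In each column, the difference 0 occurs only for two centers 0. The difference 1 occurs only for the pairs of edges in rows 1, 4, 7 and 9. On the other hand, Table \ref{tab} shows that the offset is 1 just before these four rows, and 0 before all other steps. So every step after the choice of $c$ is forced.

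In particular, the right path must use exactly $m$ edges $id$ within $\Diamond_1,$ and exactly $n$ within $\Diamond_2.$ This is possible if and only if the instruction can be executed. The maps in rows 1 to 6 give regular states since $i,j,m,n\ge0.$ Row 7 is only reached when $m',n'\ge0,$ so the remaining states are regular too. \eop

{\it Proof of Theorem \ref{moeb}(b). } By Proposition \ref{match}(i), a touching pair begins with the two edges which leave the root. By Proposition \ref{sim}, it then follows a run of $M$ through regular states. If it arrives at $s_f,$ both counters are zero. Then only the two edges to the root can follow, the state becomes $id,$ and the process starts anew. So the WSC holds by Proposition \ref{wsc}.

If $M$ does not accept, no touching pair returns to the root. Hence no touching pair contains the letter $*.$ As for \eqref{open}, it follows that the union of the sets $f\varphi_*({\rm int\,}I)$ with $f\in F^*$ is an open set for the OSC.

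If $M$ accepts, the state \eqref{conf} of each configuration on an accepting run leads to $id.$ These are infinitely many different overlap maps. By Proposition \ref{wsc} the overlap type is infinite, and Theorem \ref{conv} excludes an analytic GIFS with the OSC. \eop

\end{document}
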